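\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cp}{cap}

\begin{document}

\title{\bf Limiting Eigenvalue Distribution of Restrictions of Fourier and Hadamard Matrices with Random Phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a random square submatrix of the discrete Fourier transform (DFT) matrix, or of any complex Hadamard matrix, has the limiting eigenvalue distribution of a truncated Haar unitary once its rows are multiplied by independent uniform phases. This follows from a single ring theorem for deterministic matrices times a random diagonal. The proof needs no bound on the smallest singular value. It rests on an estimate, uniform in the matrix and the dimension, for the determinant of an arbitrary matrix with a random diagonal added.
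\end{abstract}

\section{Introduction}

The eigenvalues $\lambda_1,\dots,\lambda_n$ of an $n\times n$ matrix $N$, Hermitian or not, define a probability measure on the complex plane,
\[
\mu_N=\frac1n\sum_{i=1}^n\delta_{\lambda_i}.
\]
The oldest limit theorem for non-Hermitian $N$ is the \emph{Circular Law}: for i.i.d.\ entries of mean zero and variance $1/n$, the measure $\mu_N$ tends to the uniform distribution on the unit disc. It goes back to Ginibre and Girko, and Tao and Vu proved it in this generality~\cite{TV10}.

Haar unitary matrices give another family of examples. Keep an $m\times m$ corner of an $n\times n$ Haar unitary, where $m/n\to1-p$. The eigenvalues were studied by \.Zyczkowski and Sommers~\cite{ZS00} and by Petz and R\'effy~\cite{PR05}, and their limiting density is
\begin{equation}\label{ZS}
g_p(z)=\frac{p}{\pi(1-p)}\cdot\frac{1}{(1-|z|^2)^2},\qquad |z|^2\le 1-p .
\end{equation}
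This law belongs to the family described by the \emph{Single Ring Theorem} of Guionnet, Krishnapur and Zeitouni~\cite{GKZ11}, which treats a Haar unitary times a matrix with prescribed singular values; see also~\cite{RV14}.

Farrell~\cite{Far11} showed that, as far as \emph{singular values} are concerned, a random restriction of the DFT matrix behaves like a restriction of a Haar unitary. Related freeness theorems were proved in~\cite{TCSV10} and, for general Hadamard matrices, in~\cite{AF14}. Such results control moments, and moments do not determine the eigenvalues of a non-normal matrix. To our knowledge, neither~\eqref{ZS} nor the Single Ring Theorem has been proved with the Haar matrix replaced by the DFT or any other Hadamard matrix.

This paper proves both. Call a unitary matrix $V$ a \emph{Hadamard matrix} if all its entries have modulus $n^{-1/2}$. The DFT matrix $F$ and the Walsh matrices are examples. Let $V_{\Omega T}$ be the submatrix with rows in $\Omega$ and columns in $T$. We show that if $\Omega$ and $T$ are random sets of size $m$ and $D$ is a diagonal matrix of independent uniform phases, then $\mu_{DV_{\Omega T}}$ converges almost surely to~\eqref{ZS}. The precise statement is Theorem~\ref{first}. Theorem~\ref{general} contains the general single ring theorem, together with limit laws for sums. These cover, for instance, lattice Schr\"odinger operators with complex random potentials in every dimension.

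To find $\mu_N$ one needs $\frac1n\log|\det M|$ for $M=N-z$. Moments only give $\frac1{2n}\log\det(\eps^2+MM^*)$ for fixed $\eps>0$. The usual ways of removing $\eps$ rely on unitary invariance~\cite{RV14}, on many independent entries in each row (see~\cite{Han26} for recent work on band matrices), or on adding a dense Gaussian matrix~\cite{Sni02,GWZ14}. Our matrices have one continuous random variable per row. The closest result we know with so little randomness is that of Goldsheid and Khoruzhenko~\cite{GK00} for tridiagonal matrices.

Our substitute is Theorem~\ref{det}. For \emph{every} matrix $A$ and a random diagonal $\Xi$ with a H\"older continuous law, it shows that $\eps$ can be removed for $M=A+\Xi$, provided one first minimizes over diagonal similarities. The minimum is a capacity in the sense of Gurvits, and Lemma~\ref{gurvits} is proved by his induction for stable polynomials~\cite{Gur08}, in a weighted form close to~\cite{AO17,SV17}. Diagonal similarities appear in physics as the imaginary gauge transformations of Hatano and Nelson~\cite{HN96}. Scaling, expansion and concentration of determinants were combined by Rudelson and Zeitouni~\cite{RZ16}, for matrices with independent Gaussian entries.

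\subsection{Notation}

We write $\tr$ for the normalized trace, $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. For $S\subset\{1,\dots,n\}$, the symbol $1_S$ denotes both the indicator vector and the diagonal projection. The matrix $M^{(S)}$ is $M$ with the rows and columns in $S$ deleted, and the empty determinant is $1$. We suppress the dimension index in sequences of matrices. A sequence is \emph{bounded} if its norms are.

\begin{definition}
A complex random variable $d$ is \emph{regular} if it is bounded and there are $K,\kappa>0$ with $\P(|d-w|\le r)\le Kr^\kappa$ for all $w\in\C$ and $r>0$. A \emph{regular diagonal matrix} has independent diagonal entries with one fixed regular law.
\end{definition}

Uniform phases are regular, as is every bounded real or complex variable with a bounded density.

\begin{definition}
A sequence $W$ of possibly random matrices is \emph{negligible} if for some $c>0$ and all $k\ge1$ we have $\E\max_{x,y}|W_{xy}|^k=O(n^{-ck})$. A bounded deterministic sequence $A$ is
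\begin{itemize}
\item \emph{flat} if, for every $k\ge0$, the matrices $(AA^*)^kA$, $(AA^*)^k-\tr(AA^*)^k\,I$ and $(A^*A)^k-\tr(A^*A)^k\,I$ are negligible;
\item \emph{$*$-flat} if $w(A,A^*)-\tr w(A,A^*)\,I$ is negligible for every word $w$;
\item \emph{expanding} if there is $h>0$ such that, for all large $n$ and all $S$,
\begin{equation}\label{expand}
\|[1_S,A]\|_2^2=\sum_{i\in S,\,j\notin S}\big(|A_{ij}|^2+|A_{ji}|^2\big)\ge h\min(|S|,n-|S|).
\end{equation}
\end{itemize}
\end{definition}

\begin{note}\label{brown}
For $x$ in a tracial von Neumann algebra let $\log\Delta(x)=\frac12\int\log s\,d\mu_{x^*x}(s)$. The Fuglede--Kadison determinant $\Delta$ is multiplicative. The \emph{Brown measure} of $x$ is the probability measure with logarithmic potential $z\mapsto\log\Delta(x-z)$.

For a compactly supported law $\mu$ on $[0,\infty)$, let $\rho_\mu$ be the Brown measure of an $R$-diagonal element $x$ with $\mu_{x^*x}=\mu$. Haagerup and Larsen \cite[Theorem~4.4]{HL00} showed that $\rho_\mu$ is rotation invariant and supported on a single annulus or disc. If $\mu$ is not a point mass, their formula reads, in terms of the $\eta$-transform $\eta_\mu(y)=\int(1+ys)^{-1}d\mu(s)$,
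\begin{equation}\label{HL}
\rho_\mu\Big\{z:\ |z|^2\le\frac{1-\eta_\mu(y)}{y\,\eta_\mu(y)}\Big\}=\eta_\mu(y),\qquad y>0 .
\end{equation}
\end{note}

\begin{note}
The index $n$ may run through any increasing sequence, and all proofs apply to matrices whose dimension is merely comparable to $n$. Almost sure statements hold for every coupling of the different dimensions.
\end{note}

\section{The Determinant and the Capacity}

For $u\in\R^n$ let $e^u=\diag(e^{u_1},\dots,e^{u_n})$ and $M_u=e^{-u}Me^{u}$. This similarity preserves all principal minors but changes the singular values. For $\eps>0$ define the \emph{capacity}
\[
\Cp_\eps(M)=\inf_{u\in\R^n}\det(\eps^2+M_uM_u^*).
\]
Clearly
\begin{equation}\label{trivial}
\max(|\det M|^2,\eps^{2n})\le\Cp_\eps(M)\le\det(\eps^2+MM^*).
\end{equation}
We first show that the capacity is close to the left side when the diagonal of $M$ is random. We then give conditions under which it is close to the right side. The two steps are joined in Proposition~\ref{criterion}.

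\begin{lemma}\label{gurvits}
For every $M\in\C^{n\times n}$ and $\eps>0$,
\[
\Cp_\eps(M)\le(1+\eps)^n\sum_{S}\eps^{|S|}\,|\det M^{(S)}|^2 .
\]
\end{lemma}

\begin{proof}
Call a real polynomial \emph{stable} if it vanishes identically or has no zero with all variables in the open upper half-plane. Stability is preserved by partial differentiation and by fixing a variable at a real value \cite[Lemma~2.4]{Wag11}. It is therefore preserved by $\partial_x+\eps\partial_y$: substitute $(x+t,y+\eps t)$, differentiate in $t$, and put $t=0$.

The polynomial
\[
P_0(x,y)=\det\big(M\diag(x)M^*+\diag(y)\big)
\]
is stable, because the matrix has positive definite imaginary part when all $x_i,y_i$ lie in the upper half-plane. By the Cauchy--Binet formula $P_0$ is affine in each variable and has nonnegative coefficients. The coefficient of $\prod_{i\notin S}x_i\prod_{i\in S}y_i$ is $|\det M^{(S)}|^2$. Define
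\[
P_k=(\partial_{x_k}+\eps\partial_{y_k})P_{k-1}\big|_{x_k=y_k=0},\qquad
c_k=\inf_{x>0}\frac{P_k(x,\eps^2x)}{x_{k+1}\cdots x_n}.
\]
Every $P_k$ is stable. Taking $x_i=e^{2u_i}$ shows that $c_0=\Cp_\eps(M)$, and $c_n=P_n$ is the sum in the statement. So it suffices to prove $c_{k-1}\le(1+\eps)c_k$.

Fix positive values of the variables with index above $k$. Then
\[
P_{k-1}=\alpha+\beta x_k+\gamma y_k+\delta x_ky_k,\qquad P_k=\beta+\eps\gamma,
\]
with $\alpha,\beta,\gamma,\delta\ge0$. We have $\alpha\delta\le\beta\gamma$, since otherwise $x_k=i$, $y_k=-(\alpha+\beta i)/(\gamma+\delta i)$ would be a zero with both variables in the upper half-plane. Hence
\[
\inf_{t>0}\frac{\alpha+\beta t+\eps^2\gamma t+\eps^2\delta t^2}{t}
=\beta+\eps^2\gamma+2\eps\sqrt{\alpha\delta}
\le\beta+\eps^2\gamma+\eps(\beta+\gamma).
\]
The right side equals $(1+\eps)P_k$. Divide by $x_{k+1}\cdots x_n$ and take the infimum.
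\end{proof}

\begin{lemma}\label{moments}
Let $\xi_1,\dots,\xi_n$ be independent copies of a regular variable $\xi$. There are $C>0$ and $\lambda_0\in(0,1]$, depending only on the law of $\xi$, with the following property. If $f$ is a nonzero polynomial in $\xi_1,\dots,\xi_n$ that is affine in each variable, then $\log|f|$ is integrable and
\begin{align}
\E\log|\partial_kf|&\le\E\log|f|+C &&(1\le k\le n),\label{deriv}\\
\E|f|^\lambda&\le\exp\big(\lambda\,\E\log|f|+C\lambda^2n\big)&&(|\lambda|\le\lambda_0).\label{mgf}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $K\ge1$ and $|\xi|\le K$. For $(a,b)\ne(0,0)$ put
\[
Z=\log|a+b\xi|-\log\max(|a|,|b|).
\]
Then $Z\le\log(1+K)$. If $|a|\ge2K|b|$, then $Z\ge-\log2$. Otherwise $\max(|a|,|b|)\le2K|b|$, and
\[
\P(Z\le-t)\le\P\big(|\xi+a/b|\le2Ke^{-t}\big)\le K(2K)^\kappa e^{-\kappa t}.
\]
So $\E e^{\kappa|Z|/2}$ is bounded uniformly in $a,b$. It follows that, for suitable $C$ and $\lambda_0$,
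\begin{equation}\label{onevar}
|\E Z|\le C,\qquad \E e^{\lambda(Z-\E Z)}\le e^{C\lambda^2}\quad(|\lambda|\le\lambda_0).
\end{equation}

Since $\xi$ has no atoms, $f\neq0$ almost surely. Write $f=a+b\xi_k$, where $a$ and $b=\partial_kf$ depend only on the other variables, and let $Z_k$ be the corresponding variable $Z$. The first bound in~\eqref{onevar} gives~\eqref{deriv}. Iterating~\eqref{deriv} along a monomial of maximal degree shows that $\log|f|$ is integrable.

Let $\E_k$ denote integration over $\xi_k$ alone. The $k$th martingale difference of $\log|f|$ is
\[
Y_k=\E[Z_k-\E_kZ_k\mid\xi_1,\dots,\xi_k].
\]
By Jensen's inequality and~\eqref{onevar}, $\E[e^{\lambda Y_k}\mid\xi_1,\dots,\xi_{k-1}]\le e^{C\lambda^2}$. Multiplying these bounds gives~\eqref{mgf}.
\end{proof}

\begin{theorem}\label{det}
Let $\Xi$ be a regular diagonal matrix. There are $c,C,\eps_0>0$, depending only on the law of its entries, such that for every $n$, every $A\in\C^{n\times n}$ and every $\eps\in(0,\eps_0]$, the matrix $M=A+\Xi$ satisfies
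\begin{equation}\label{main}
0\le\frac1{2n}\E\log\Cp_\eps(M)-\frac1n\E\log|\det M|\le C\,\frac{\log\log(1/\eps)}{\log(1/\eps)} .
\end{equation}
Moreover, for $0<t\le1$,
\begin{equation}\label{conc}
\P\big(\big|\log|\det M|-\E\log|\det M|\big|\ge tn\big)\le2e^{-ct^2n}.
\end{equation}
\end{theorem}

\begin{proof}
The determinant is a nonzero polynomial in the diagonal entries of $\Xi$, affine in each. Thus~\eqref{conc} follows from~\eqref{mgf} and Markov's inequality. The lower bound in~\eqref{main} follows from~\eqref{trivial}.

Put $L=\E\log|\det M|$. Differentiating $\det M$ in the variables indexed by $S$ gives $\det M^{(S)}$. By Lemma~\ref{moments}, for $0<\lambda\le\lambda_0$,
\[
\E|\det M^{(S)}|^\lambda\le\exp\big(\lambda L+C\lambda|S|+C\lambda^2n\big).
\]
Raise the inequality of Lemma~\ref{gurvits} to the power $\lambda/2\le1$ and use subadditivity of this power:
\begin{align*}
\E\,\Cp_\eps(M)^{\lambda/2}
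&\le(1+\eps)^{\lambda n/2}\sum_S\eps^{\lambda|S|/2}\,\E|\det M^{(S)}|^\lambda\\
&\le(1+\eps)^{\lambda n/2}\,e^{\lambda L+C\lambda^2n}\,\big(1+e^{C\lambda}\eps^{\lambda/2}\big)^n .
\end{align*}
Jensen's inequality now gives
\[
\frac1{2n}\E\log\Cp_\eps(M)-\frac Ln\le\frac\eps2+C\lambda+\frac{e^{C\lambda}\eps^{\lambda/2}}{\lambda}.
\]
Choose $\lambda=4\log\log(1/\eps)/\log(1/\eps)$. This is at most $\lambda_0$ for small $\eps$, and it makes $\eps^{\lambda/2}=(\log(1/\eps))^{-2}$.
\end{proof}

\begin{note}
The infimum over similarities cannot be omitted. Let $A$ have $2$'s on the superdiagonal and zeros elsewhere, and let $\|\Xi\|\le1$. Then $|\det M|\le1$. But $M$ has a minor of order $n-1$ equal to $2^{n-1}$, so $\det(\eps^2+MM^*)\ge\eps^24^{n-1}$.
\end{note}

The next lemma says when the infimum is nearly attained at $u=0$. Define the \emph{imbalance} of $M$ by
\[
b_i=\eps^2\big[(\eps^2+MM^*)^{-1}-(\eps^2+M^*M)^{-1}\big]_{ii},\qquad b=\max_i|b_i| .
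\]
Since $MM^*$ and $M^*M$ have the same eigenvalues, $\sum_ib_i=0$.

\begin{lemma}\label{balance}
If $b=0$, then $\Cp_\eps(M)=\det(\eps^2+MM^*)$. If $\|M\|\le K$ and $M$ satisfies~\eqref{expand}, then
\[
\log\Cp_\eps(M)\ge\log\det(\eps^2+MM^*)-Cbn,
\]
where $C$ depends only on $\eps$, $K$ and $h$.
\end{lemma}

\begin{proof}
Let $\Psi(u)=\log\det(\eps^2+M_uM_u^*)$. Adding a constant vector to $u$ does not change $\Psi$.

We first compute its derivatives. Let $G$ be the $n\times2n$ matrix $[M,\ \eps I]$, and for $v\in\R^{2n}$ let $\phi(v)=\log\det(Ge^{2v}G^*)$. If $\Pi$ is the orthogonal projection onto the range of $e^vG^*$, then
\[
\partial_x\phi=2\Pi_{xx},\qquad \partial_x\partial_y\phi=4\delta_{xy}\Pi_{xx}-4|\Pi_{xy}|^2 .
\]
We have $\Psi(u)=\phi(u\oplus u)-2\sum_iu_i$. At $v=u\oplus u$, the range of $\Pi$ is that of $R=\binom{M_u^*}{\eps I}$, and its orthogonal complement is the range of $R'=\binom{\eps I}{-M_u}$. Therefore $\partial_i\Psi=2(\Pi_{ii}+\Pi_{n+i,n+i}-1)$, and
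\begin{equation}\label{grad}
|\partial_i\Psi|\le2,\qquad \partial_i\Psi(0)=2b_i,\qquad \partial_i\partial_j\Psi\le0\quad(i\ne j).
\end{equation}
For $w\in\R^n$ let $\tilde w=\diag(w\oplus w)$. The second derivative of $\Psi$ in the direction $w$ is $4\|(I-\Pi)\tilde w\Pi\|_2^2$. Now
\[
R'^*(I-\Pi)\tilde w\Pi R=R'^*\tilde wR=\eps\,[\diag(w),M_u^*],
\]
and $\|R\|^2=\|R'\|^2=\eps^2+\|M_u\|^2$. Hence
\begin{equation}\label{hess}
\partial_w^2\Psi(u)\ge\frac{4\eps^2\,\|[\diag(w),M_u]\|_2^2}{(\eps^2+\|M_u\|^2)^2}.
\end{equation}
In particular $\Psi$ is convex, which proves the first claim.

For the second claim assume $b>0$. If $u=t1_S$ with $0\le t\le1$, then $\|M_u\|\le eK$ and $\|[1_S,M_u]\|_2\ge e^{-1}\|[1_S,M]\|_2$. Also $|\sum_{i\in S}b_i|\le b\min(|S|,n-|S|)$. So \eqref{expand}, \eqref{grad} and~\eqref{hess} give a constant $c=c(\eps,K,h)>0$ such that, for $0\le r\le1$,
\[
\Psi(r1_S)-\Psi(0)\ge(cr^2-2br)\min(|S|,n-|S|).
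\]
Put $r=2b/c$. If $r>1$, the claim follows from~\eqref{trivial} with a suitable $C$. Otherwise
\begin{equation}\label{local}
\Psi(r1_S)\ge\Psi(0)\qquad\text{for every }S.
\end{equation}

We claim that $0$ then minimizes $\Psi$ on the lattice $r\mathbb Z^n$. This is the optimality criterion for $L$-convex functions~\cite{Mur03}, and we recall its proof. Let $u\in r\mathbb Z^n$. After adding a constant we may assume $u\ge0$. Put $u^k=\min(u,kr)$, so that $u^{k+1}=u^k+r1_S$ with $S=\{i:u_i>kr\}$. The vector $u^k$ equals $kr$ on $S$ and is at most $kr$ elsewhere. By the last inequality in~\eqref{grad}, the increment $\Psi(w+r1_S)-\Psi(w)$ is nonincreasing in each $w_j$ with $j\notin S$. Comparing $w=u^k$ with the constant vector $kr$ gives
\[
\Psi(u^{k+1})-\Psi(u^k)\ge\Psi(r1_S)-\Psi(0)\ge0 .
\]
Summing over $k$ proves the claim.

Finally, rounding any $u\in\R^n$ to the nearest lattice point changes $\Psi$ by at most $rn$, by~\eqref{grad}. Thus $\inf\Psi\ge\Psi(0)-2bn/c$.
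\end{proof}

\begin{proposition}\label{criterion}
Let $M=A+\Xi$, where $A$ is bounded and deterministic and $\Xi$ is a regular diagonal matrix. Suppose $\E\tr(MM^*)^k\to\int s^k\,d\sigma(s)$ for all $k$, where $\sigma$ is a compactly supported law. Assume either that $A^T=A$, or that $A$ is expanding and
\begin{equation}\label{diagonal}
\max_i\big|[(MM^*)^k-(M^*M)^k]_{ii}\big|\to0\quad\text{in probability, for every }k.
\end{equation}
Then, almost surely,
\[
\frac1n\log|\det M|\to\frac12\int\log s\,d\sigma(s)>-\infty .
\]
\end{proposition}

\begin{proof}
Fix $\eps\le\eps_0$. If $A^T=A$, then $MM^*$ is the entrywise complex conjugate of $M^*M$, so $b=0$. In the other case $M$ satisfies~\eqref{expand}, which does not involve the diagonal. Approximating $s\mapsto\eps^2/(\eps^2+s)$ uniformly by polynomials shows that $b\to0$ in probability. Since $b\le1$, also $\E b\to0$.

In both cases Lemma~\ref{balance} gives
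\[
\lim\frac1n\E\log\Cp_\eps(M)=\lim\frac1n\E\log\det(\eps^2+MM^*)=\int\log(\eps^2+s)\,d\sigma(s).
\]
By~\eqref{main}, every limit point of $\frac1n\E\log|\det M|$ is within $C\log\log(1/\eps)/\log(1/\eps)$ of half this integral, and in particular is finite. Letting $\eps\to0$ proves convergence of the expectations. Almost sure convergence follows from~\eqref{conc} and the Borel--Cantelli lemma.
\end{proof}

It remains to provide a way of checking~\eqref{diagonal}. The next lemma is an entrywise form of asymptotic freeness. Estimates of this kind appear in~\cite{Far11,AF14,DLS23}, and we include a short proof.

\begin{lemma}\label{entries}
Let $\omega_1,\dots,\omega_n$ be independent. Let $E_1,\dots,E_l$ be bounded block diagonal matrices with $n$ blocks, all of size $1$ or all of size $2$, whose $i$th blocks are mean-zero functions of $\omega_i$. Let $B_0,\dots,B_l$ be deterministic, bounded and negligible. Then $W=B_0E_1B_1\cdots E_lB_l$ is negligible.
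\end{lemma}

\begin{proof}
We use induction on $l$, the case $l=0$ being the hypothesis. Write $W^{s,t}=B_sE_{s+1}\cdots E_tB_t$. Let $\zeta$ be the largest modulus of an entry of any $W^{s,t}$ with $(s,t)\ne(0,l)$. By induction there is $c>0$ with $\|\zeta\|_{L^k}=O(n^{-c})$ for all $k$.

Fix $x$ and $y$. Let $\alpha_i$ be the sum over $t<l$ of the norms of the parts of row $x$ of $W^{0,t}$ that lie in block $i$. Define $\beta_i$ in the same way from column $y$ of the matrices $W^{s,l}$ with $s>0$. Then
\[
\sum_i\alpha_i^2\le C,\qquad\sum_i\beta_i^2\le C,\qquad\alpha_i\le C\zeta .
\]
Let $e_j^i$ be $E_j$ with all blocks except the $i$th set to zero. Let $W_{(i)}$ be $W$ with every $E_j$ replaced by $E_j-e^i_j$, so that $W_{(i)}$ does not depend on $\omega_i$. Expanding, $W-W_{(i)}$ is a signed sum of the terms
\begin{equation}\label{terms}
W^{0,j_1-1}e^i_{j_1}W^{j_1,j_2-1}e^i_{j_2}\cdots e^i_{j_r}W^{j_r,l},\qquad r\ge1,\quad j_1<\dots<j_r .
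\end{equation}
Hence $g_i=(W-W_{(i)})_{xy}$ satisfies $|g_i|\le C\alpha_i\beta_i$, and $\sum_i|g_i|^2\le C\zeta^2$.

Let $\mathcal F_i=\sigma(\omega_1,\dots,\omega_i)$. The martingale differences of $W_{xy}$ are $\E[g_i|\mathcal F_i]-\E[g_i|\mathcal F_{i-1}]$. Stein's inequality \cite[Chapter~IV]{Ste70} states that, for $1<k<\infty$, conditioning the $g_i$ along a filtration increases $\|(\sum_i|g_i|^2)^{1/2}\|_{L^k}$ by at most a factor $C_k$. Together with Burkholder's inequality it gives
\[
\|W_{xy}-\E W_{xy}\|_{L^k}\le C_k\|\zeta\|_{L^k},\qquad k\ge2 .
\]

For the mean, put $W'=W^{1,l}$. Since $e_1^i$ has mean zero and is independent of $W'_{(i)}$,
\[
\E W_{xy}=\sum_i\E\big[B_0e_1^i(W'-W'_{(i)})\big]_{xy}.
\]
Expand $W'-W'_{(i)}$ as in~\eqref{terms}. Each resulting term contains a factor $e_1^iW^{1,j-1}e_j^i$, which has norm at most $C\zeta$. So by the Cauchy--Schwarz inequality
\[
|\E W_{xy}|\le C\,\E\Big[\zeta\sum_i\alpha_i\beta_i\Big]\le C\,\E\zeta .
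\]
Thus $\|W_{xy}\|_{L^k}=O(n^{-c})$ for all $k$, uniformly in $x,y$. Summing high moments over the $O(n^2)$ entries shows that $W$ is negligible with exponent $c/2$.
\end{proof}

\begin{note}\label{centering}
We use Lemma~\ref{entries} together with the usual centering procedure. Let $\mathcal A$ and $\mathcal B$ be unital algebras, each with a unital linear functional. Take a product of elements of the two algebras, and repeatedly split each factor into its mean and a centered part. The product becomes $\psi+R$, where $\psi\in\mathcal B$ and $R$ is a linear combination of alternating products of centered elements, each with at least one factor from $\mathcal A$. The coefficients are universal polynomials in the moments. For free algebras, $\psi$ is the conditional expectation of the product onto $\mathcal B$, and its mean is the mean of the product.
\end{note}

\section{Limiting Empirical Distributions}

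\begin{theorem}\label{first}
Let $V$ be any sequence of $n\times n$ Hadamard matrices, and let $m/n\to1-p$ with $p\in(0,1)$. Let $\Omega$ and $T$ be uniformly random $m$-element subsets of $\{1,\dots,n\}$, either independent or equal, with their elements listed in any order. Let $D$ be an $m\times m$ diagonal matrix whose entries are independent, uniform on the unit circle, and independent of $V_{\Omega T}$. Then $\mu_{DV_{\Omega T}}$ converges weakly, almost surely, to the density
\[
g_p(z)=\frac{p}{\pi(1-p)(1-|z|^2)^2},\qquad |z|^2\le1-p .
\]
The same holds for any regular law on the unit circle that is invariant under $d\mapsto-d$.
\end{theorem}

This is deduced from the first part of the following theorem.

\begin{theorem}\label{general}
Let $A$ be a bounded deterministic sequence, and let $D$ be a regular diagonal matrix with entries distributed as $d$. The following limits hold weakly, almost surely.
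\begin{enumerate}
\item[(a)] Let $A$ be expanding and flat, with $\mu_{A^*A}\to\mu$. Suppose that $d$ and $-d$ have the same law and that $|d|$ is bounded away from zero. If $\nu$ is the law of $|d|^2$, then $\mu_{DA}\to\rho_{\mu\boxtimes\nu}$.
\item[(b)] Let $A$ be expanding and $*$-flat, and let its $*$-moments converge to those of $a$. Then $\mu_{A+D}$ tends to the Brown measure of $a+d$, where $d$ is realized as a normal element $*$-free from $a$.
\item[(c)] Let $A^T=A$, and let the expected $*$-moments of $A+D$ converge to those of $x$. Then $\mu_{A+D}$ tends to the Brown measure of $x$.
\end{enumerate}
\end{theorem}

We comment on these statements before proving them. When $p<1/2$, a positive proportion of the singular values of $V_{\Omega T}$ equal $1$. For the DFT they correspond to vectors supported in $T$ whose transform is supported in $\Omega$. Theorem~\ref{first} shows that, nevertheless, asymptotically all eigenvalues lie in the disc of radius $\sqrt{1-p}$. As $p\to1$, the density $g_p$ rescaled to the unit disc tends to the Circular Law.

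Every Hadamard matrix is itself flat and expanding. So part~(a) gives $\mu_{DV}\to\rho_\nu$, which is the Single Ring Theorem with a deterministic $V$ in place of the Haar unitary. If the phase of $d$ is uniform and independent of $|d|$, then $\nu$ can be any law with compact support in $(0,\infty)$. Real examples are included as well, for instance a Walsh matrix with $d$ uniform on $[-2,-1]\cup[1,2]$.

Part~(c) requires neither flatness nor expansion. Take $A$ to be the adjacency matrix of a growing cube in $\mathbb Z^\ell$. The expected $*$-moments of $A+D$ converge to those of the operator on the whole lattice, since they are averages of local quantities. Hence, for every $\ell$ and every regular complex potential, the eigenvalues have a limiting distribution, namely the Brown measure of that operator.

The continuity of the law of $d$ is essential in Lemma~\ref{moments}. Phases confined to arbitrarily short fixed arcs around $\pm1$ are allowed, but we do not treat exact signs, or $V_{\Omega T}$ with no phases at all. We also make no claim about the extreme eigenvalues.

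\begin{proof}[Proof of Theorem~\ref{general}]
We begin with Girko's reduction. Let $N$ be a bounded random sequence, and suppose that for almost every $z$ the function
\[
U_n(z)=\frac1n\log|\det(N-z)|=\int\log|w-z|\,d\mu_N(w)
\]
converges almost surely to the logarithmic potential $U(z)$ of a probability measure $\rho$. By Fubini's theorem, almost surely $U_n\to U$ almost everywhere. The $U_n$ are bounded in $L^2$ on bounded sets, so the convergence holds in $L^1_{\rm loc}$. Taking Laplacians gives $\mu_N\to\rho$. It therefore suffices to find $\lim U_n(z)$ for each fixed $z\ne0$.

Part~(c) is now Proposition~\ref{criterion} with $\Xi=D-z$.

\medskip
\emph{Part (a).} Write $DA-z=DM$, where $M=A+\Xi$ and $\Xi=-zD^{-1}$. Since $|d|$ is bounded above and below, $\Xi$ is regular. Put
\[
H=\begin{pmatrix}0&A\\A^*&0\end{pmatrix},\qquad X=\begin{pmatrix}0&\Xi\\\Xi^*&0\end{pmatrix},
\]
so that $(H+X)^{2k}=(MM^*)^k\oplus(M^*M)^k$.

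Flatness says that $H^j-(\tr H^j)I$ is negligible for every $j$. Pairing the indices $i$ and $n+i$ makes $X$ block diagonal with independent $2\times2$ blocks. By the symmetry of $d$, each $\E X^j$ is a multiple of the identity. Apply Note~\ref{centering} to the polynomials in $H$, with the functional $\tr$, and the polynomials in $X$, with the functional $\E$. By Lemma~\ref{entries},
\[
(H+X)^{2k}=\psi_n(X)+\text{negligible},
\]
where $\psi_n$ is a polynomial of bounded degree with convergent coefficients. Every power of $X$ has the same entry at $(i,i)$ as at $(n+i,n+i)$. This proves~\eqref{diagonal}. It also shows that $\E\tr(MM^*)^k$ tends to the $2k$th moment of the free additive convolution of two symmetric laws: that of $\pm\sqrt s$ with $s\sim\mu$, and that of $\pm|z/d|$.

Let $a$ and $t$ be $*$-free $R$-diagonal elements with $\mu_{a^*a}=\mu$ and $\mu_{t^*t}=\nu$. Then $t^{-1}$ is $R$-diagonal too. For a sum of $*$-free $R$-diagonal elements, the symmetrized law of the modulus is the free convolution of the symmetrized laws of the two moduli \cite[Proposition~3.5]{HL00}. So the convolution above is the symmetrized law of $|a-zt^{-1}|$. Proposition~\ref{criterion}, and Hoeffding's inequality for $\frac1n\log|\det D|$, give almost surely
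\[
U_n(z)\to\log\Delta(t)+\log\Delta(a-zt^{-1})=\log\Delta(ta-z).
\]
The element $ta$ is $R$-diagonal, and $(ta)^*(ta)$ has law $\mu\boxtimes\nu$. Its Brown measure is therefore $\rho_{\mu\boxtimes\nu}$.

\medskip
\emph{Part (b).} Let $M=A+D-z$ and $x=a+d-z$. Let $\mathcal E$ be the conditional expectation onto the algebra generated by $d$. Apply Note~\ref{centering} and Lemma~\ref{entries} to the $*$-polynomials in $A$ and in $D$. Up to negligible matrices,
\[
(MM^*)^k=\psi_n(D),\qquad (M^*M)^k=\psi'_n(D).
\]
Here $\psi_n$ and $\psi_n'$ are $*$-polynomials of bounded degree whose coefficients converge, and the limits satisfy $\psi(d)=\mathcal E(xx^*)^k$ and $\psi'(d)=\mathcal E(x^*x)^k$. In particular the expected moments of $MM^*$ converge to those of $xx^*$. To obtain~\eqref{diagonal} we must show that $\psi(d)=\psi'(d)$.

We use Voiculescu's subordination theorem~\cite{Voi00}. It states that if $Y_1,Y_2$ are self-adjoint and free over $M_2(\C)$, and $\beta\in M_2(\C)$ has positive imaginary part, then the conditional expectation of $(\beta-Y_1-Y_2)^{-1}$ onto the algebra generated by $M_2(\C)$ and $Y_2$ equals $(\omega-Y_2)^{-1}$ for some $\omega\in M_2(\C)$. For each $y>0$ this gives
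\[
(\mathrm{id}\otimes\mathcal E)\begin{pmatrix}iy&-x\\-x^*&iy\end{pmatrix}^{-1}
=\begin{pmatrix}\omega_{11}&\omega_{12}-d\\\omega_{21}-d^*&\omega_{22}\end{pmatrix}^{-1}.
\]
The diagonal entries on the left are $-iy\,\mathcal E(y^2+xx^*)^{-1}$ and $-iy\,\mathcal E(y^2+x^*x)^{-1}$, which have the same nonzero trace. The entries of the matrix on the right commute, so the diagonal entries of its inverse are $\omega_{22}$ and $\omega_{11}$ times one and the same function of $d$. Hence $\omega_{11}=\omega_{22}$, and
\[
\mathcal E(y^2+xx^*)^{-1}=\mathcal E(y^2+x^*x)^{-1}.
\]
Expanding in $1/y$ gives $\psi(d)=\psi'(d)$. Proposition~\ref{criterion} now yields $U_n(z)\to\log\Delta(a+d-z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{first}]
We check that $A=V_{\Omega T}$ almost surely satisfies the hypotheses of Theorem~\ref{general}(a). None of them is affected by the order of the rows or columns. We have $\|A\|\le1$, and $A$ is expanding because
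\[
\|[1_S,A]\|_2^2=\frac{2|S|(m-|S|)}{n}\ge\frac mn\min(|S|,m-|S|).
\]

For flatness, first let $P$ and $Q$ be diagonal projections with independent Bernoulli entries of mean $m/n$. Take them independent or equal, as in the statement. Let $\tilde P=P-\E P$ and $\tilde Q=Q-\E Q$. Apply Note~\ref{centering} to the algebras generated by $VQV^*$ and by $P$, whose centered elements are the multiples of $V\tilde QV^*$ and of $\tilde P$. This gives
\begin{equation}\label{PVQ}
(PVQV^*P)^k=\alpha_nI+\beta_nP+R,
\end{equation}
where $\alpha_n,\beta_n$ are deterministic and convergent, and $R$ is a linear combination of alternating products of $V\tilde QV^*$ and $\tilde P$, each containing $V\tilde QV^*$.

Apart from diagonal factors at the two ends, each such product has the form in Lemma~\ref{entries}, with $B_j\in\{V,V^*\}$ and $\omega_i=(P_{ii},Q_{ii})$. This stays true after multiplication by $V$ on the right. So $R$ and $(PVQV^*P)^kV$ are negligible. The same argument applies with $(P,V,Q)$ replaced by $(Q,V^*,P)$.

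Now condition on both projections having rank $m$. This event has probability at least $(n+1)^{-2}$, and under it the supports of $P$ and $Q$ are distributed as $\Omega$ and $T$. The entries of a negligible matrix are polynomially small outside an event of probability $O(n^{-J})$, for every $J$. That bound survives the conditioning. The matrices $(AA^*)^k$ and $(AA^*)^kA$ are submatrices of $(PVQV^*P)^k$ and $(PVQV^*P)^kV$, and similarly for $(A^*A)^k$. So by the Borel--Cantelli lemma, $A$ is almost surely flat.

By~\eqref{PVQ} and Note~\ref{centering}, $\mu_{A^*A}$ converges almost surely to a law $\mu$ such that $p\delta_0+(1-p)\mu$ is the law of the product of two free projections of trace $1-p$. This is the law found in~\cite{Far11}. Its $\eta$-transform satisfies
\[
\eta(1-\eta)=y(\eta-p)^2,
\]
as one also sees by squaring the $S$-transform $(1+w)/(1-p+w)$ of a projection.

We condition on $A$ and apply Theorem~\ref{general}(a) with $\nu=\delta_1$. The limit is $\rho_\mu$, and it remains to compute it. Put $t=\eta_\mu(y)$, so that $\eta=p+(1-p)t$. The last equation becomes
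\[
\frac{1-t}{yt}=\frac{(1-p)t}{p+(1-p)t}.
\]
As $y$ ranges over $(0,\infty)$, the value $t$ ranges over $(0,1)$. By~\eqref{HL}, the disc whose squared radius $r^2$ equals the right side has measure $t$. Solving for $t$,
\[
\rho_\mu\{|z|\le r\}=\frac{p\,r^2}{(1-p)(1-r^2)},\qquad 0<r^2<1-p .
\]
Differentiating in $r^2$ and dividing by $\pi$ gives $g_p$.
\end{proof}

We close with the additive analogue, for both the DFT and a Haar unitary $\mathcal U$.

\begin{corollary}
Let $D$ be a regular diagonal matrix, and let $A$ be independent of $D$ and of one of the following forms.
\begin{enumerate}
\item[(i)] $A=F\Lambda F^*$, where $\Lambda$ is diagonal with independent entries distributed as a bounded nonconstant complex variable $a$.
\item[(ii)] $A=\mathcal UB\,\mathcal U^*$, where $B$ is bounded and deterministic, and its $*$-moments converge to those of a nonscalar element $a$.
\end{enumerate}
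Then $\mu_{A+D}$ converges almost surely to the Brown measure of $a+d$, with $a$ and $d$ $*$-free.
\end{corollary}

\begin{proof}
We verify the hypotheses of Theorem~\ref{general}(b) almost surely. Let $v>0$ be the variance of $a$.

In case (i), every entry of a word in $A,A^*$ is an average of $n$ independent bounded variables. The diagonal entries equal the normalized trace and the others have mean zero. Hoeffding's inequality gives $*$-flatness and convergence of the $*$-moments. The matrix $(|A_{ij}|^2)$ is circulant, with eigenvalues $\theta_l=\frac1n\sum_k\Lambda_{kk}\overline{\Lambda_{k+l,k+l}}$, indices being taken modulo $n$. By the bounded differences inequality, almost surely $\theta_0\to\E|a|^2$ and $\theta_l\to|\E a|^2$ uniformly over $l\neq0$. Hence
\[
\|[1_S,A]\|_2^2\ge2\big(\theta_0-\max_{l\ne0}|\theta_l|\big)\frac{|S|(n-|S|)}n=(2v+o(1))\frac{|S|(n-|S|)}n .
\]

In case (ii) we use concentration on the unitary group~\cite{Mec19}: a function that is $L$-Lipschitz for $\|\cdot\|_2$ deviates from its mean by $t$ with probability at most $2e^{-cnt^2/L^2}$. Applied to the entries of $\mathcal Uw(B,B^*)\mathcal U^*$, whose mean is $\tr w(B,B^*)I$, this gives $*$-flatness. For $i\ne j$ we have $\E|A_{ij}|^2=(v+o(1))/n$. So for $1\le|S|\le n/2$ the Lipschitz function $\|[1_S,A]\|_2$ has second moment at least $(v+o(1))|S|$ and variance $O(1/n)$. It falls below $\frac12\sqrt{v|S|}$ with probability at most $2e^{-c'n|S|}$. There are at most $n^{k}$ sets of size $k$, so a union bound and the Borel--Cantelli lemma give~\eqref{expand}.
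\end{proof}

\begin{thebibliography}{99}

\bibitem{AO17} N.~Anari and S.~Oveis Gharan, \emph{A generalization of permanent inequalities and applications in counting and optimization}, Proc. 49th ACM STOC, 2017.

\bibitem{AF14} G.~W. Anderson and B.~Farrell, \emph{Asymptotically liberating sequences of random unitary matrices}, Adv. Math. \textbf{255} (2014), 381--413.

\bibitem{DLS23} R.~Dudeja, Y.~M. Lu, and S.~Sen, \emph{Universality of approximate message passing with semirandom matrices}, Ann. Probab. \textbf{51} (2023).

\bibitem{Far11} B.~Farrell, \emph{Limiting empirical singular value distribution of restrictions of unitary matrices}, arXiv preprint, 2010; see also J. Fourier Anal. Appl. \textbf{17} (2011), 733--753.

\bibitem{GK00} I.~Ya. Goldsheid and B.~A. Khoruzhenko, \emph{Eigenvalue curves of asymmetric tridiagonal random matrices}, Electron. J. Probab. \textbf{5} (2000).

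\bibitem{GKZ11} A.~Guionnet, M.~Krishnapur, and O.~Zeitouni, \emph{The single ring theorem}, Ann. of Math. (2) \textbf{174} (2011), 1189--1217.

\bibitem{GWZ14} A.~Guionnet, P.~M. Wood, and O.~Zeitouni, \emph{Convergence of the spectral measure of non-normal matrices}, Proc. Amer. Math. Soc. \textbf{142} (2014), 667--679.

\bibitem{Gur08} L.~Gurvits, \emph{Van der Waerden/Schrijver--Valiant like conjectures and stable (aka hyperbolic) homogeneous polynomials: one theorem for all}, Electron. J. Combin. \textbf{15} (2008), R66.

\bibitem{HL00} U.~Haagerup and F.~Larsen, \emph{Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras}, J. Funct. Anal. \textbf{176} (2000), 331--367.

\bibitem{Han26} Y.~Han, \emph{The circular law for non-Hermitian random band matrices: optimal bandwidth, periodic profile and discrete law}, arXiv:2609.01295, 2026.

\bibitem{HN96} N.~Hatano and D.~R. Nelson, \emph{Localization transitions in non-Hermitian quantum mechanics}, Phys. Rev. Lett. \textbf{77} (1996), 570--573.

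\bibitem{Mec19} E.~S. Meckes, \emph{The random matrix theory of the classical compact groups}, Cambridge University Press, 2019.

\bibitem{Mur03} K.~Murota, \emph{Discrete convex analysis}, SIAM, 2003.

\bibitem{PR05} D.~Petz and J.~R\'effy, \emph{Large deviation for the empirical eigenvalue density of truncated Haar unitary matrices}, Probab. Theory Relat. Fields \textbf{133} (2005), 175--189.

\bibitem{RV14} M.~Rudelson and R.~Vershynin, \emph{Invertibility of random matrices: unitary and orthogonal perturbations}, J. Amer. Math. Soc. \textbf{27} (2014), 293--338.

\bibitem{RZ16} M.~Rudelson and O.~Zeitouni, \emph{Singular values of Gaussian matrices and permanent estimators}, Random Structures Algorithms \textbf{48} (2016), 183--212.

\bibitem{Sni02} P.~\'Sniady, \emph{Random regularization of Brown spectral measure}, J. Funct. Anal. \textbf{193} (2002), 291--313.

\bibitem{Ste70} E.~M. Stein, \emph{Topics in harmonic analysis related to the Littlewood--Paley theory}, Princeton University Press, 1970.

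\bibitem{SV17} D.~Straszak and N.~K. Vishnoi, \emph{Real stable polynomials and matroids: optimization and counting}, Proc. 49th ACM STOC, 2017.

\bibitem{TV10} T.~Tao and V.~Vu, \emph{Random matrices: universality of ESDs and the circular law}, with an appendix by M.~Krishnapur, Ann. Probab. \textbf{38} (2010), 2023--2065.

\bibitem{TCSV10} A.~Tulino, G.~Caire, S.~Shamai, and S.~Verd\'u, \emph{Capacity of channels with frequency-selective and time-selective fading}, IEEE Trans. Inform. Theory \textbf{56} (2010), 1187--1215.

\bibitem{Voi00} D.~Voiculescu, \emph{The coalgebra of the free difference quotient and free probability}, Int. Math. Res. Not. (2000), no.~2, 79--106.

\bibitem{Wag11} D.~G. Wagner, \emph{Multivariate stable polynomials: theory and applications}, Bull. Amer. Math. Soc. \textbf{48} (2011), 53--84.

\bibitem{ZS00} K.~\.Zyczkowski and H.-J. Sommers, \emph{Truncations of random unitary matrices}, J. Phys. A \textbf{33} (2000), 2045--2057.

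\end{thebibliography}

\end{document}
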